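# Norms and Euler characteristics over higher local fields

Claude

*Autonomous unpublished manuscript*

Let $V$ be a proper scheme over an $n$-dimensional local field $K$. We prove that the quotient of the Milnor group $K_n^M(K)$ by the norms from the closed points of $V$ is finite, of order dividing the Euler characteristic of every coherent sheaf on $V$. Nothing is assumed about the characteristics, the singularities of $V$, or the existence of a regular model. In particular, every $n$-dimensional local field has the property $C_1^n$ predicted by Kato and Kuzumaki [KK], in the strong form introduced by Wittenberg [Wi].

The integrality theorem of Deligne and Esnault [DE] belongs to a line of work, continued in [BER], in which cohomological vanishing on a variety over a local field yields a rational point on the special fibre of a regular model. The papers [ELW] and [Wi] ask what Euler characteristics say about the points of the variety itself. Using Gabber's alterations, they obtain answers away from the residue characteristic $p$. Wittenberg also proved that $p$-adic fields are $C_1^1$. Gambardella and Kartas [GK] recently obtained the strong form for $\mathbb Q_p$, and the Kato–Kuzumaki conjecture for the perfection of $\mathbb F_p((t_1))\cdots((t_n))$. To my knowledge, the $p$-part of the strong form was open for higher local fields such as $\mathbb Q_p\{\{t\}\}$ and $\mathbb F_q((t_1))\cdots((t_n))$, where the residue field is imperfect. The result falls short of the conjecture of [ELW] on the index, which is not proved here (see Remark 0.5).

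The dévissage below is that of [ELW]. Ramification is detected on curves by a lemma of Kerz and Schmidt [KS]; see also [HT]. The use of blow-ups at a fixed point is in the spirit of the appendix by Kollár and Szabó to [RY].

For a proper scheme $V$ over a field $K$, we write $K(v)$ for the residue field of a closed point $v$. For a coherent sheaf $E$ we put $\chi_K(V,E)=\sum(-1)^i\dim_K H^i(V,E)$.

**Definition 0.1.** A finite Galois extension $L/K$ is *split by $V$* if $L$ embeds over $K$ into $K(v)$ for every closed point $v$ of $V$. The field $K$ has *property (S)* if the following holds for every finite extension $K'/K$. Whenever a finite Galois extension $L/K'$ is split by a proper $K'$-scheme $V$, the degree $[L:K']$ divides $\chi_{K'}(V,E)$ for every coherent sheaf $E$ on $V$.

**Theorem 0.2.** *Finite fields and algebraically closed fields have property (S). Let $R$ be an excellent henselian discrete valuation ring, with fraction field $K$ and residue field $k$. If $k$ has property (S) and is not formally real, then $K$ has property (S).*

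*Proof.* The hypotheses pass to finite extensions, so we take $K'=K$. Let $L/K$ be split by $V$, with Galois group $G$. We argue by induction on $\dim V$, for all finite extensions of the ground field at once.

The extension $L$ is split by every proper scheme mapping to $V$. The Grothendieck group of coherent sheaves on $V$ is generated by the structure sheaves of integral closed subschemes. If $f:V'\to V$ is a proper birational morphism of integral schemes, then $[Rf_*\mathcal O_{V'}]-[\mathcal O_V]$ comes from a closed subscheme of smaller dimension. We may therefore assume that $V$ is integral, normal and projective. It then suffices to find one proper birational morphism $V'\to V$ such that $|G|$ divides $\chi_K(V',\mathcal O)$.

The statement for algebraically closed fields is trivial. If the ground field $K$ is finite, put $K_1=H^0(V,\mathcal O)$. By the Lang–Weil estimates, $V$ has closed points of coprime degrees over $K_1$. Hence $L\subset K_1$, and $|G|$ divides $[K_1:K]$, which divides $\chi_K(V,\mathcal O)$.

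Now let $K$ be the fraction field of $R$, and let $F$ be the function field of $V$. Embed $L$ in an algebraic closure of $F$. As $V$ is normal, it is a scheme over $K_1=F\cap L$. It splits $L/K_1$, and $\chi_K=[K_1:K]\,\chi_{K_1}$. Replacing $K$ by $K_1$, we may assume that $FL=F\otimes_KL$ is a field.

Choose an integral projective flat model $X_0$ of $V$ over $R$. Apply the equivariant alteration theorem ([dJ], Theorem 5.13 and Corollary 5.15) to the normalization of $X_0$ in $FL$, with its action of $G$. It provides

- a regular integral projective $R$-scheme $Y$, with a faithful action of a finite group $\Gamma$,
- a surjection $\rho:\Gamma\to G$ and an equivariant alteration from $Y$ to that normalization,

such that $K(Y)^\Gamma$ is purely inseparable over $F$. The main point is the following assertion.

$$\textit{If }\sigma\in\Gamma\textit{ fixes a closed point }y\textit{ of }Y,\textit{ then }\rho(\sigma)=1.\tag{0.1}$$

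Suppose that it fails. Replacing $\sigma$ by a power, we may assume that $\rho(\sigma)$ has prime order $\ell$ and that the order of $\sigma$ is a power of $\ell$. Put
$$F_0=K(Y)^{\sigma},\qquad F_1=K(Y)^{\sigma^\ell},\qquad L_0=L^{\rho(\sigma)}.$$
Then $F_1=F_0\otimes_{L_0}L$ is cyclic of degree $\ell$ over $F_0$.

Let $T$ be any normal scheme which is projective and birational over $Y/\langle\sigma\rangle$, and let $T_1$ be its normalization in $F_1$. On generic fibres, $T_1\to T$ is the étale covering $T_K\otimes_{L_0}L\to T_K$. Since $T_K$ maps to $V$, we have:

$$T_1\to T\textit{ splits over every closed point of }T_K.\tag{0.2}$$

We shall contradict (0.2). Let $A=\mathcal O_{Y,y}$, with maximal ideal $\mathfrak m$, residue field $\kappa$ and dimension $m$. The point $y$ lies on the special fibre, and $\kappa$ is finite over $k$. There are two cases.

*(1) $\sigma$ acts trivially on $\kappa$.* We first construct a divisorial valuation of $K(Y)$, centred at $y$, whose inertia group contains $\sigma$.

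Let $x_1,\dots,x_m$ be a regular system of parameters and $a_1,\dots,a_m$ positive integers. Filter the ring by the ideals generated by the monomials of weight $\ge j$, where $x_i$ has weight $a_i$. The associated graded ring is a polynomial ring in $m$ variables over the residue field. The filtration thus defines a discrete valuation $w$. Its residue field consists of the homogeneous fractions of degree $0$, and has transcendence degree $m-1$ over $\kappa$.

If $\ell=\operatorname{char}\kappa$, then $\sigma$ is unipotent on $\mathfrak m/\mathfrak m^2$. Choose the parameters so that
$$\sigma x_i-x_i\in(x_{i+1},\dots,x_m)+\mathfrak m^2,$$
and take $a_i=m+i$. Elements of $\mathfrak m^2$ have value at least $2m+2$, so $w(\sigma x_i-x_i)>w(x_i)$. Also $\sigma a-a\in\mathfrak m$ for all $a\in A$. Hence $\sigma$ preserves $w$ and acts trivially on the graded ring.

If $\ell\ne\operatorname{char}\kappa$, let $e$ be the order of $\sigma$. Let $A'$ be a localization of $A[\zeta]/(\zeta^e-1)$ at a maximal ideal where $\zeta$ is a primitive $e$-th root of unity. This is a regular local ring, étale over $A$, and $\sigma$ acts on it fixing $\zeta$. As $e$ is invertible, $A'$ has parameters with $\sigma x_i=\zeta^{a_i}x_i$ for some integers $a_i>0$. With these weights, $\sigma$ acts by $\zeta^j$ in degree $j$ of the graded ring. It therefore acts trivially on the residue field of $w$. We restrict $w$ to $K(Y)$.

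In both cases the whole group $\langle\sigma\rangle$ lies in the inertia group of $w$. So $F_1/F_0$ is ramified at the divisorial valuation $w|_{F_0}$. Choose $T$ on which this valuation is given by a prime divisor $D$. It is a component of the special fibre.

We now use [KS], Lemma 2.4, which states the following. Let $B$ be an excellent normal local ring, and consider a Galois étale covering of prime degree of a nonempty open subscheme $U\subset\operatorname{Spec}B$. Suppose that it is ramified along a codimension one component of the complement of $U$. Then there is a one-dimensional integral closed subscheme $C\subset\operatorname{Spec}B$, meeting $U$, such that the induced covering of the normalization of $C$ is ramified.

Take for $B$ the local ring of $T$ at a closed point of $D$, and for $U$ the generic fibre of $\operatorname{Spec}B$. By the dimension formula, the generic point of $C$ is a closed point of $T_K$. The covering does not split there, which contradicts (0.2).

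*(2) $\sigma$ acts nontrivially on $\kappa$.* Then $\kappa_1=\kappa^{\sigma^\ell}$ has degree $\ell$ over $\kappa_0=\kappa^\sigma$. Let $Y'$ be the blow-up of $Y$ at $y$. Its exceptional divisor $P$ is the space of lines in $\Theta=(\mathfrak m/\mathfrak m^2)^\vee$. Take $T=Y'/\langle\sigma\rangle$, so that $T_1=Y'/\langle\sigma^\ell\rangle$. As $T$ is normal and excellent, the points of $P$ with regular image in $T$ form a dense open subset $P^\circ$.

Extend $\sigma|_\kappa$ to an element $\tilde\sigma\in\operatorname{Gal}(\kappa^{\rm sep}/\kappa_0)$ which topologically generates a pro-$\ell$ group. This group is nontrivial. It is torsion free by the Artin–Schreier theorem, because $\kappa_0$ is not formally real. So it is isomorphic to $\mathbb Z_\ell$.

Consequently $\tilde\sigma\mapsto\sigma\otimes\tilde\sigma$ defines a continuous semilinear action on $\Theta\otimes_\kappa\kappa^{\rm sep}$. By Hilbert's Theorem 90, this vector space descends to the fixed field of $\tilde\sigma$, which is infinite. Hence $P^\circ(\kappa^{\rm sep})$ contains a fixed point. The underlying closed point $y'\in P^\circ$ is fixed by $\sigma$.

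Let $t_1\in T_1$ and $t_0\in T$ be the images of $y'$. The field $\kappa(y')^{\sigma^\ell}$ contains $\kappa_1$ and is purely inseparable over $\kappa(t_1)$. Thus $\sigma$ fixes $t_1$ and acts nontrivially on $\kappa(t_1)$. It follows that $T_1\to T$ is étale over $t_0$, with connected fibre.

The regular local ring $\mathcal O_{T,t_0}$ has a quotient which is a discrete valuation ring in which a uniformizer $\pi$ of $R$ is nonzero. Indeed, in dimension at least two, take two members $x_1,x_2$ of a regular system of parameters. The elements $x_1+x_2^j$, $j\ge1$, are pairwise non-associate primes. Divide by one which does not divide $\pi$, and continue.

Over this discrete valuation ring, the covering is finite étale with connected closed fibre. Its generic fibre is therefore connected. This again contradicts (0.2), and (0.1) is proved.

Put $\Gamma'=\ker\rho$. By (0.1), no nontrivial element of $G$ fixes a closed point of $Y/\Gamma'$. The function field of $Y/\Gamma'$ is purely inseparable over $FL$. We remove this inseparability by defining $X_1$ to be the topological space $Y/\Gamma'$ with the sheaf of rings $\mathcal O_{Y/\Gamma'}\cap FL$.

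In characteristic $0$ nothing changes. In characteristic $p$, this sheaf contains the $q$-th powers of all local sections of $\mathcal O_{Y/\Gamma'}$, for some power $q$ of $p$. By the Artin–Tate lemma, $X_1$ is a scheme of finite type over $R$, and $Y/\Gamma'\to X_1$ is a finite homeomorphism. The scheme $X_1$ is normal, with function field $FL$. It is projective, since the $q$-th power of an ample invertible sheaf on $Y/\Gamma'$ descends to it.

The group $G$ acts on $X_1$, and the stabilizers of closed points are trivial. The quotient $X=X_1/G$ is a normal projective model of $F$ dominating $X_0$. We show that $|G|$ divides $\chi_K(X_K,\mathcal O)$.

Let $R_L$ be the ring of integers of $L$, with residue field $k_L$, and let $I\subset G$ be the inertia group. As $X_1$ is normal, it is a flat projective $R_L$-scheme. Its generic fibre is $X_K\otimes_KL$. Put $W=X_1\otimes_{R_L}k_L$. Then
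$$\chi_K(X_K,\mathcal O)=\chi_L(X_K\otimes_KL,\mathcal O)=\chi_{k_L}(W,\mathcal O).$$

The group $I$ acts $k_L$-linearly on $W$ with trivial stabilizers. So $W\to W/I$ is finite étale of degree $|I|$. The Euler characteristic of the structure sheaf is multiplicative in finite étale coverings of proper schemes ([Fu], Example 18.3.9). This gives
$$\chi_{k_L}(W,\mathcal O)=|I|\cdot\chi_{k_L}(W/I,\mathcal O).$$

The group $G/I$ acts faithfully on $k_L$, and its fixed field $k'$ is finite over $k$. The quotient $Z=W/G$ is a projective $k'$-scheme. By Galois descent, $W/I=Z\otimes_{k'}k_L$. Hence
$$\chi_K(X_K,\mathcal O)=|I|\cdot\chi_{k'}(Z,\mathcal O).\tag{0.3}$$

Since $G/I$ permutes the closed points of $W/I$ freely, the extension $k_L/k'$ is split by $Z$. By property (S) for $k$, the order of $G/I$ divides $\chi_{k'}(Z,\mathcal O)$. Together with (0.3), this finishes the proof. $\square$

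Recall that $K$ is an *$n$-dimensional local field* if there are fields $K=k_n,k_{n-1},\dots,k_0$ such that $k_0$ is finite and each $k_i$, $i\geq1$, is complete for a discrete valuation with residue field $k_{i-1}$. For a proper $K$-scheme $V$, let $N_j(V)\subset K_j^M(K)$ be the subgroup generated by the norms from the groups $K_j^M(K(v))$, where $v$ runs over the closed points.

**Corollary 0.3.** *Let $K$ be an $n$-dimensional local field and $V$ a nonempty proper $K$-scheme. Let $L_V$ be the largest abelian extension of $K$ split by $V$. Then*
$$K_n^M(K)/N_n(V)\cong\operatorname{Gal}(L_V/K),$$
*and the order of this finite group divides $\chi_K(V,E)$ for every coherent sheaf $E$ on $V$.*

*Proof.* Complete discrete valuation rings are excellent and henselian, and none of the $k_i$ is formally real. By Theorem 0.2 and induction on $n$, the field $K$ has property (S). Only the isomorphism remains to be proved. It is a form of Kato's local class field theory, and we give the deduction.

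First we dispose of inseparable residue fields. Let $M$ be an $n$-dimensional local field of characteristic $p$, so that $[M:M^p]=p^n$. The group $K_n^M(M)/p$ embeds in $\Omega^n_M$ ([BK], Theorem 2.1). It is therefore generated by symbols $\{a_1,\dots,a_n\}$ whose entries form a $p$-basis. By the projection formula, such a symbol is the norm of $\{a_1^{1/p},\dots,a_n^{1/p}\}$ from $M^{1/p}$.

The cokernel of the norm from $M^{1/p}$ is thus $p$-divisible. It is also killed by $p^n$, so it vanishes. Iterating, we see that the norm on $K_n^M$ is surjective for every finite purely inseparable extension of $M$. We may therefore replace each $K(v)$ by the separable closure of $K$ in it. Let $\mathcal G_v$ be the corresponding open subgroup of $\mathcal G=\operatorname{Gal}(K^{\rm sep}/K)$.

Both groups in the statement are killed by the degree of any closed point. It suffices to compare them modulo each prime power $\ell^r$. Put $\Lambda=\mathbb Z/\ell^r$. As usual, $\Lambda(n)$ denotes $\mu_{\ell^r}^{\otimes n}$ if $\ell\neq\operatorname{char}K$, and $W_r\Omega^n_{\log}[-n]$ if $\ell=\operatorname{char}K$.

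We use three published facts, valid for all finite separable extensions $M$ of $K$.

- The symbol map gives an isomorphism $K_n^M(M)/\ell^r\cong H^n(M,\Lambda(n))$, under which norms correspond to corestrictions ([BK], [Vo]).
- One has $\operatorname{cd}_\ell K=n+1$ if $\ell\ne\operatorname{char}K$ ([Ka2]), and $\operatorname{cd}_\ell K\le1$ otherwise.
- One has $H^{n+1}(M,\Lambda(n))\cong\Lambda$, compatibly with corestriction ([Ka1]).

By the second fact, the functor $J\mapsto H^{n+1}(K,J\otimes\Lambda(n))$ is right exact on finite $\Lambda[\mathcal G]$-modules. By the third, on the group ring of a finite quotient of $\mathcal G$ it takes the value $\Lambda$, with trivial action. It is therefore isomorphic to the functor of coinvariants $J\mapsto J_{\mathcal G}$.

For a nonempty finite set $S$ of closed points, consider the exact sequence
$$0\to J\to Q=\bigoplus_{v\in S}\Lambda[\mathcal G/\mathcal G_v]\to\Lambda\to0.$$
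It splits as a sequence of $\Lambda$-modules. Take cohomology after tensoring with $\Lambda(n)$. This identifies the quotient of $K_n^M(K)/\ell^r$ by the norms from the points of $S$ with
$$\ker(J_{\mathcal G}\to Q_{\mathcal G})=\operatorname{coker}\big(H_1(\mathcal G,Q)\to H_1(\mathcal G,\Lambda)\big)=\operatorname{coker}\Big(\bigoplus_{v\in S}\mathcal G_v^{\rm ab}\to\mathcal G^{\rm ab}/\ell^r\Big).$$
These groups are finite and decrease as $S$ grows. For large $S$ they equal $\operatorname{Gal}(L_V/K)/\ell^r$. $\square$

For varieties of the kind considered in [BER], the Euler characteristic is $1$ and the quotient vanishes.

**Corollary 0.4.** *Let $K$ be an $n$-dimensional local field. Then $N_n(V)=K_n^M(K)$ in each of the following cases.*

1. *$V\subset\mathbb P^N_K$ is the zero scheme of forms of positive degrees $d_1,\dots,d_s$ with $\sum d_i\le N$. In particular, $K$ is $C_1^n$.*
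2. *$V$ is proper, $H^0(V,\mathcal O)=K$ and $H^i(V,\mathcal O)=0$ for $i>0$.*
3. *$K$ has characteristic $0$, and $V$ is smooth, projective and geometrically rationally connected.*

*Proof.* In case 1, the homology sheaves of the Koszul complex of the forms are $\mathcal O_V$-modules. The terms of this complex are $\mathcal O$ in degree $0$, and sums of sheaves $\mathcal O(-d)$ with $1\le d\le N$ in the other degrees. The latter have no cohomology. So the alternating sum of the Euler characteristics of the homology sheaves is $1$, and Corollary 0.3 applies.

In case 2, one has $\chi_K(V,\mathcal O)=1$. Case 3 is a special case of case 2, by Hodge symmetry and the vanishing of regular differential forms on a rationally connected variety. $\square$

**Remark 0.5.** The weight $n$ in Corollary 0.3 cannot be lowered. Let $t_1,\dots,t_n$ be a system of local parameters of $K$, with $n\ge1$. Let $\psi$ be the character of prime order $\ell$ lifted from a character of the finite field $k_0$. Let $V$ be the Severi–Brauer variety of the cyclic algebra $(\psi,t_n)$. Then $\chi_K(V,\mathcal O)=1$.

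By the projection formula, every element of $N_{n-1}(V)$ has zero cup product with $(\psi,t_n)$. On the other hand, the cup product of $\{t_1,\dots,t_{n-1}\}$ with $(\psi,t_n)$ generates $H^{n+1}(K,\mathbb Z/\ell(n))$. Hence $N_{n-1}(V)\ne K_{n-1}^M(K)$.

When $k$ is algebraically closed, this Brauer obstruction disappears. The conjecture of [ELW] (see [Ko], Conjecture 38) then predicts that the index of $V$ divides every $\chi_K(V,E)$. Theorem 0.2 proves this divisibility only for the degree of a Galois extension common to all the residue fields. The index can be divisible by $p$ although there is no such extension, and the argument above gives no information in that situation.

## References

[BER] P. Berthelot, H. Esnault, K. Rülling, Rational points over finite fields for regular models of algebraic varieties of Hodge type $\ge1$, Ann. of Math. **176** (2012).

[BK] S. Bloch, K. Kato, $p$-adic étale cohomology, Publ. Math. IHÉS **63** (1986).

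[dJ] A. J. de Jong, Families of curves and alterations, Ann. Inst. Fourier **47** (1997).

[DE] P. Deligne, H. Esnault, Appendix to H. Esnault, Deligne's integrality theorem in unequal characteristic and rational points over finite fields, Ann. of Math. **164** (2006).

[ELW] H. Esnault, M. Levine, O. Wittenberg, Index of varieties over Henselian fields and Euler characteristics of coherent sheaves, J. Algebraic Geom. **24** (2015).

[Fu] W. Fulton, *Intersection Theory*, second edition, Springer, 1998.

[GK] F. Gambardella, K. Kartas, Transfer principles and the Kato–Kuzumaki conjecture, arXiv:2603.01815.

[HT] K. Hübner, M. Temkin, The wild ramification locus, preprint.

[Ka1] K. Kato, A generalization of local class field theory by using $K$-groups II, J. Fac. Sci. Univ. Tokyo Sect. IA **27** (1980).

[Ka2] K. Kato, Galois cohomology of complete discrete valuation fields, in *Algebraic K-theory, Part II*, Lecture Notes in Math. **967**, Springer, 1982.

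[KK] K. Kato, T. Kuzumaki, The dimension of fields and algebraic $K$-theory, J. Number Theory **24** (1986).

[KS] M. Kerz, A. Schmidt, On different notions of tameness in arithmetic geometry, Math. Ann. **346** (2010).

[Ko] J. Kollár, Esnault–Levine–Wittenberg indices, arXiv:1312.3923.

[RY] Z. Reichstein, B. Youssin, Essential dimensions of algebraic groups and a resolution theorem for $G$-varieties, with an appendix by J. Kollár and E. Szabó, Canad. J. Math. **52** (2000).

[Vo] V. Voevodsky, On motivic cohomology with $\mathbb Z/l$-coefficients, Ann. of Math. **174** (2011).

[Wi] O. Wittenberg, Sur une conjecture de Kato et Kuzumaki concernant les hypersurfaces de Fano, Duke Math. J. **164** (2015).
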